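\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}

\title{Classifying TQFTs in all even dimensions above two\\ via handle decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known TQFTs over $\C$ in even dimensions above two come from state sums and finite path integrals.
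Atiyah's axioms do not ask for such an origin,
and results on the resulting invariants usually assume semisimplicity, unitarity or extendedness.
We show, with none of these assumptions,
that every oriented TQFT over $\C$ of even dimension $n \geq 4$ is a finite direct sum of higher gauge theories.
These are sums over a tangential structure with $\pi$-finite fibre, weighted by a bordism character.
The homotopy type of the structure is reconstructed from the state spaces of boundaries of handlebodies.

We also prove that TQFTs distinguish all exotic spheres of even dimension $n \geq 6$.
In odd dimensions they distinguish all exotic spheres modulo those that bound parallelisable manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

Topological quantum field theories (TQFTs) have a short definition \cite{Atiyah88},
and in dimension two they have a short classification by commutative Frobenius algebras.
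In higher dimensions, one mostly constructs examples and then asks what they see.

In dimension four, the standard examples are the Crane--Yetter model \cite{CYK} and its $G$-crossed generalisation \cite{Cui}.
B\"arenz and Barrett \cite{BB} and B\"arenz \cite{Baerenz} rewrote them in terms of handle decompositions,
and found that they generically depend on classical data only.
Reutter \cite{Reutter} explained this by semisimplicity.
Reutter and Schommer-Pries \cite{RSP} then showed that semisimple TQFTs of any even dimension are invariant under stable diffeomorphism.
They also proved a partial converse using \emph{finite gauge theories},
which generalise the models of Dijkgraaf and Witten \cite{DW} and of Quinn \cite{Quinn}.

This leaves open whether there are other, stronger theories.
We show that in even dimensions there are none (Theorem \ref{thm:main}):

\begin{theorem*}
Let $n \geq 4$ be even.
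Every symmetric monoidal functor from the oriented $n$-dimensional bordism category to complex vector spaces
is isomorphic to a finite direct sum of finite gauge theories $Z_{X,\omega,\lambda}$.
Here $X \to BSO$ is a fibration whose fibre is connected and has finite homotopy groups, vanishing in degrees $\geq n/2$.
Further, $\omega$ is a character of the bordism group $\Omega_n^X$, and $\lambda \in \C^\times$.
If $\Gamma(M)$ denotes the space of $X$-structures on a closed manifold $M$, then:
\[
Z_{X,\omega,\lambda}(M) = \lambda^{\chi(M)} \sum_{\psi \in \pi_0 \Gamma(M)} \omega(M,\psi) \prod_{i \geq 1} \lvert \pi_i(\Gamma(M),\psi) \rvert^{(-1)^i}
\]
\end{theorem*}

In particular, the semisimplicity hypothesis in \cite{Reutter, RSP} is automatic for such functors,
and they are determined by their values on closed manifolds.

Exotic spheres are the natural test for the strength of these invariants.
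It is asked in \cite[Question 1.3]{RSP} whether TQFTs distinguish all of them in dimensions above four.
Those that do not bound spin manifolds are detected \cite{RSP}.
Those of dimension $4k-1$ that bound parallelisable manifolds are not, as Gripaios and Randal-Williams proved recently \cite{GRW}.
We settle every remaining case except that of the Kervaire sphere (Theorem \ref{thm:spheres}):

\begin{theorem*}
Let $n \geq 5$.
Two homotopy $n$-spheres with different classes in $\Theta_n / bP_{n+1}$ are distinguished by a finite gauge theory.
Hence TQFTs distinguish all homotopy spheres if $n$ is even,
and they detect exactly the class in $\Theta_n/bP_{n+1}$ if $n \equiv 3 \bmod 4$.
\end{theorem*}

In odd dimensions $n \geq 5$ we still prove semisimplicity of the local operators and recover the gauge fields,
but we do not obtain a classification.

\subsection*{Handles and cells}

A handle is a thickened cell.
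Below the middle dimension, the thickening carries no information besides a stable vector bundle,
and homotopic attaching maps are isotopic.
A TQFT therefore assigns a commutative algebra to each cell complex of small dimension.
In a gauge theory, this is the algebra of functions on the fields over the complex.

We reverse this observation and \emph{define} the fields as the spectrum of the algebra.
The gluing law of the TQFT turns into the Mayer--Vietoris axiom,
so the fields are represented by a space $X$.
If $n$ is even, every handle of an $(n+1)$-dimensional bordism is attached along a sphere of small dimension,
possibly after turning the bordism upside down.
This produces the bordism character.

\subsection*{Outline}

Section \ref{sec:intro} recalls TQFTs and finite gauge theories.
Section \ref{sec:spheres} shows that products of spheres have invertible values in every TQFT of dimension at least four.
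Section \ref{sec:calculus} develops the calculus of insertions along cell complexes and proves that its algebras are semisimple.
The space $X$ is constructed in Section \ref{sec:fields},
and the classification is completed in Section \ref{sec:theory}.
Consequences, including those for exotic spheres, are in Section \ref{sec:consequences}.
Section \ref{sec:related} discusses odd dimensions and related work.

\section{Introduction to TQFTs and finite gauge theories}
\label{sec:intro}

\subsection{TQFTs and local operators}

Manifolds are smooth, compact and oriented.
A \textbf{TQFT} of dimension $n$ is a symmetric monoidal functor $Z$ from the $n$-dimensional bordism category to ordinary complex vector spaces.
Table \ref{table:notation} collects our notation.

\begin{table}[ht]
\centering
\begin{tabular}{ll}
\toprule
Closed connected $M$ minus an open ball & $M^\circ$ \\
Its local operator & $[M] = Z(M^\circ) \in Z(S^{n-1})$ \\
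Products of spheres & $s_j = [S^j \times S^{n-j}]$ \\
Maximal dimension of a thin complex & $d = \lfloor n/2 \rfloor - 1$ \\
Thickening of a thin complex, and its algebra & $V(K)$, \quad $O(K) = Z(\partial V(K))$ \\
Indicator function of a field $u$ & $\one_u$ \\
\bottomrule
\end{tabular}
\caption{Notation for an $n$-dimensional TQFT $Z$.}
\label{table:notation}
\end{table}

The following facts are standard.
State spaces are finite-dimensional, and diffeomorphisms act on them through their isotopy classes.
Closing up a bordism from $Y$ to $Y$ computes its trace, so $\dim Z(Y) = Z(S^1 \times Y)$.

The \textbf{local operators} $Z(S^{n-1})$ form a commutative Frobenius algebra, whose linear form we call $\varepsilon$.
We have $[M \cs M'] = [M][M']$ and $\varepsilon([M]) = Z(M)$.
The \textbf{handle element} $h = [S^1 \times S^{n-1}]$ computes the trace of multiplication by $a$:
\begin{equation}
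\label{eq:trace}
\tr(a) = \varepsilon(ha)
\end{equation}
Hence $h$ annihilates all nilpotent elements.
On each local factor of the algebra, either $h$ is invertible and the factor is $\C$, or $h^2 = 0$.
The algebra is semisimple iff $h$ is invertible.

By \cite[Theorem 1]{Sawin}, a decomposition of $Z(S^{n-1})$ into factors is induced by a decomposition of $Z$ into a direct sum of TQFTs.
We call $Z$ \textbf{simple} if $Z(S^{n-1}) = \C$.
In that case $Z(S^n) = \varepsilon(1) \neq 0$.

\begin{lemma}[{Compare \cite{Reutter, RSP}}]
\label{lem:iota}
Let $k, l \geq 1$ and $n = k+l+1$.
Regard $Z(S^k \times S^l)$ as the algebra of local operators of $Z(- \times S^l)$.
The complement of the standard $D^{k+1} \times S^l \subset D^n$ defines a surjective algebra homomorphism
$\iota \colon Z(S^k \times S^l) \to Z(S^{n-1})$.
It sends the handle element to $s_1 s_{l+1}$.
\end{lemma}
\begin{proof}
Parallel copies of the standard sphere bound disjoint disks and can be separated, so $\iota$ is multiplicative.
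Inserting a local operator at a point of $D^{k+1} \times S^l$ gives a preimage of that operator.
The handle element is sent to the class of $\partial((S^1 \times S^k)^\circ \times D^{l+1})$.
This is the boundary of a ball with a 1-handle and a trivially attached $k$-handle,
so it is $(S^1 \times S^{n-1}) \cs (S^k \times S^{l+1})$.
\end{proof}

\subsection{Finite gauge theories}
\label{sec:gauge}

Every manifold is a space over $BSO$ by means of its stable tangent bundle.

\begin{definition}
A \textbf{finite structure} is a fibration $X \to BSO$ whose fibre $\Phi$ is connected and has finitely many nonzero homotopy groups, all finite.
For a space $W$ over $BSO$, let $\Gamma(W)$ be the space of lifts to $X$.
The elements of $[W,X] = \pi_0 \Gamma(W)$ are called \textbf{fields}.
If $W$ is a finite complex, the \textbf{weight} of a field $\psi$ is
$\mu(W,\psi) = \prod_{i \geq 1} \lvert \pi_i(\Gamma(W),\psi) \rvert^{(-1)^i}$.
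The bordism group of closed $n$-manifolds with a field is $\Omega_n^X$.
\end{definition}

\begin{definition}
A TQFT $Z$ is \textbf{graded} by $X$ if it is equipped with decompositions
\[
Z(Y) = \bigoplus_{\phi \in [Y,X]} Z(Y,\phi), \qquad Z(W) = \sum_{\psi \in [W,X]} Z(W,\psi)
\]
that are compatible with diffeomorphisms and disjoint unions, subject to two conditions.
The map $Z(W,\psi)$ is supported on the summands given by the restrictions of $\psi$ to the two ends of $W$.
For composable bordisms,
\begin{equation}
\label{eq:gluing}
Z(W_2,\psi_2) \circ Z(W_1,\psi_1) = \sum_{\psi|W_i = \psi_i} Z(W_2 \circ W_1, \psi).
\end{equation}
\end{definition}

We recall the finite path integral from \cite{RSP}.
For a character $\omega \colon \Omega_n^X \to \C^\times$ and $\lambda \in \C^\times$,
there is an invertible field theory of $X$-manifolds, valued in super lines, with partition function $\lambda^\chi \omega$.
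Summing over $X$-structures gives an oriented theory $Z' = Z_{X,\omega,\lambda}$, the \textbf{finite gauge theory}.
By construction it is graded by $X$, and it has these properties:
\begin{enumerate}
\item[(G1)] $Z'(Y,\phi)$ is the space of coinvariants of a super line under $\pi_1(\Gamma(Y),\phi)$.
\item[(G2)] If the source and target of $Z'(W,\psi)$ are nonzero,
it is a positive multiple of the isomorphism given by the invertible theory.
\item[(G3)] For closed $M$, $Z'(M,\psi) = \lambda^{\chi(M)} \mu(M,\psi)\, \omega(M,\psi)$.
\end{enumerate}

\begin{lemma}
All state spaces of $Z_{X,\omega,\lambda}$ are even, so it is a TQFT in our sense.
\end{lemma}
\begin{proof}
If $Z'(Y,\phi) \neq 0$, then $\pi_1(\Gamma(Y),\phi)$ acts trivially on the line.
So $\omega$ takes the same value on all fields on $S^1 \times Y$ that restrict to $\phi$,
namely the superdimension of the line.
One of these fields extends over $D^2 \times Y$, so the value is $1$.
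\end{proof}

\section{Products of spheres}
\label{sec:spheres}

\begin{theorem}
\label{thm:invertible}
Let $Z$ be a TQFT of dimension $n \geq 4$.
Then $Z(S^{n-1})$ is semisimple, and $s_j$ is invertible for $1 \leq j \leq n/2$.
\end{theorem}
\begin{proof}
We prove below (Proposition \ref{prop:R}) that for $n = 4$ the theory $Z(- \times S^1)$ has semisimple local operators.
By Lemma \ref{lem:iota}, the local operators of any $Z$ are a quotient of those of $Z(- \times S^1)$.
The first claim follows by induction on $n$, and it shows that $s_1$ is invertible.

Let $2 \leq j \leq n/2$.
The theory $Z(- \times S^{j-1})$ has dimension at least four, unless $n = 4$, where Proposition \ref{prop:R} applies.
So its handle element is invertible, and so is the image $s_1 s_j$ under $\iota$.
\end{proof}

\subsection{Dehn twists}

\begin{lemma}
\label{lem:diagonalisable}
In a simple 3-dimensional TQFT $T$, Dehn twists act diagonalisably on $T(S^1 \times S^1)$.
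\end{lemma}
\begin{proof}
Let $P$ be the pair of pants.
Write $A$ for $T(S^1 \times S^1)$ with the product $P \times S^1$, and $A'$ for the same space with the product $S^1 \times P$.
Elements of $A$ can be inserted along framed knots, and parallel insertions multiply.
Thus $A$ acts on the state space of a surface along any simple closed curve.
The actions along disjoint curves commute.

Let $a \in A$ be nilpotent.
Let $x \in A' \otimes A'$ be the value of $S^1 \times (I \times S^1)$ with $a$ inserted along $\mathrm{pt} \times \mathrm{pt} \times S^1$.
For $m \geq 1$, let $\Sigma$ consist of two $m$-holed tori joined by $m$ annuli.
By \eqref{eq:trace}, $\tr(x^m)$ is the value of $S^1 \times \Sigma$ with $a$ inserted along the core of each annulus.
This is the trace of a product of commuting nilpotent operators on $T(\Sigma)$, so it vanishes.
Therefore $x$ is nilpotent.

By Lemma \ref{lem:iota}, filling the first circle with a disk and dividing by $T(S^3)$ is a character $\iota$ of $A'$.
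Filling both ends of $x$ gives $S^2 \times S^1$ with $a$ inserted along $\mathrm{pt} \times S^1$.
Hence $0 = (\iota \otimes \iota)(x) = \varepsilon_A(a)/T(S^3)^2$.
So the nilradical of $A$ is an ideal in the kernel of the Frobenius form, and $A$ is semisimple.

Let $\tau$ be the Dehn twist along $\mathrm{pt} \times S^1$.
Choose $f \colon P \to S^1$ of degree one on the outgoing circle and on one incoming circle, and constant on the other.
The diffeomorphism $(y,u) \mapsto (y,f(y)u)$ of $P \times S^1$ shows that $\tau(ab) = \tau(a)b$.
So $\tau$ is multiplication by $\tau(1)$, which is diagonalisable.
All other Dehn twists are conjugate to $\tau^{\pm 1}$.
\end{proof}

For the rest of this section, $Z$ is 4-dimensional, $T = Z(S^1 \times -)$ and $R = T(S^2)$.
The symbols $[Y]$, $h$ and $\varepsilon$ refer to $T$.

\begin{lemma}
\label{lem:finite order}
Dehn twists of $S^1 \times S^1$ act with finite order on $T(S^1 \times S^1)$.
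\end{lemma}
\begin{proof}
The representation $\rho$ of $\SL_2(\Z)$ on this space extends to $\SL_3(\Z)$,
because the space is the value of $Z$ on the 3-torus.
Superrigidity states that every finite-dimensional complex representation of $\SL_3(\Z)$
agrees on a subgroup of finite index with an algebraic representation of $\SL_3(\C)$
(\cite[\S 16]{BMS}, \cite[Chapter 16]{Morris}).
So $\rho$ agrees with an algebraic representation $\hat\rho$ of $\SL_2(\C)$ on a subgroup $\Lambda \subset \SL_2(\Z)$ of finite index.

Let $T_c$ be a simple summand of $T$.
The subspace $T_c(S^1 \times S^1)$ is invariant under $\hat\rho$, since $\Lambda$ is Zariski dense.
A nontrivial power of a Dehn twist lies in $\Lambda$.
It acts on this subspace unipotently, and also diagonalisably by Lemma \ref{lem:diagonalisable}, hence trivially.
It normally generates $\SL_2(\C)$, so $\Lambda$ acts trivially on the subspace.
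Therefore $T_c$ takes only finitely many values on torus bundles.

For a closed connected 3-manifold $Y$, a 1-handle followed by a cancelling 2-handle makes $Z(Y)$ a retract of $Z(Y \cs (S^1 \times S^2))$.
We use this twice, and recall that $h^2$ vanishes on the local factors of $R$ other than $\C$:
\[
0 \leq T(Y) = \dim Z(Y) \leq \varepsilon([Y] h^2) = \sum_{T_c \text{ simple}} h_c^2 \, T_c(Y)
\]
Here $h_c \in \C$ is the component of $h$.
Taking torus bundles for $Y$, we see that the character of $\rho$ is bounded.

Choose $\gamma \in \Lambda$ with an eigenvalue $t > 1$.
Then $\tr \rho(\gamma^m) = \sum_w t^{mw}$, where $w$ runs over the weights of $\hat\rho$.
The weights are symmetric about $0$, so they all vanish, and $\rho$ is trivial on $\Lambda$.
\end{proof}

\subsection{A periodic diffeomorphism}

Let $g$ be a diffeomorphism of $Y^\circ$ that is the identity near the boundary.
Its mapping torus has boundary $S^1 \times S^2$.
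We write $[g] \in R$ for the value of $Z$ on it, so that $[\mathrm{id}] = [Y]$.

By Dirichlet's theorem, we may fix an odd prime $p$ such that $p-1$ is a multiple of the order in Lemma \ref{lem:finite order}.

\begin{lemma}
\label{lem:periodic}
Let $Y$ be the connected sum of $p-1$ copies of $S^1 \times S^2$.
There is a diffeomorphism $g$ of $Y^\circ$ with $[g] = 1$
such that $g^p$ is isotopic to the identity relative to the boundary.
\end{lemma}
\begin{proof}
Let $E$ be the exterior of an unknot in $D^3$, with longitude and meridian coordinates $(l,m)$ on its boundary torus.
Choose $f \colon E \to S^1$ equal to $m$ on this torus and to $1$ on $\partial D^3$.
The $r$-fold cyclic cover of $D^3$ branched along the unknot is
\[
Q_r = \{ (x,u) \in E \times S^1 \mid u^r = f(x) \} \cup (S^1 \times D^2),
\]
where $(l,w) \in S^1 \times \partial D^2$ is glued to $x = (l,w^r)$, $u = w$.
It is a 3-sphere with $r$ balls removed.
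The group $C_r$ of $r$-th roots of unity acts by multiplying $u$ and $w$.

The mapping torus of the generator is $N_r = (Q_r \times S^1)/C_r$, where $C_r$ acts inversely on the last coordinate $v$.
The functions $(x,uv)$ and $(l,wv,v^r)$ identify $N_r$ with
$(E \times S^1) \cup (S^1 \times D^2 \times S^1)$, glued by
\[
(l,w,s) \longmapsto ((l, w^r s^{-1}), w).
\]
The gluing map for $r = p$ is the one for $r = 1$, followed by $(l,m,t) \mapsto (l, m t^{p-1}, t)$.
The latter acts trivially by the choice of $p$.
Thus $Z(N_p) = Z(N_1)$.
The same coordinates identify $N_1 = D^3 \times S^1$ with $((D^3 \times C_p) \times S^1)/C_p$,
which is the mapping torus of a cyclic permutation of $p$ balls.

Now let $g_0$ rotate each sphere $\lvert x \rvert = \text{const}$ in $D^3$ about the vertical axis.
We take the angle to be $2\pi(p+1)/p$ for $\lvert x \rvert \leq 1/2$, and $0$ near the boundary.
Scaling the angle gives an isotopy to the identity, so $[g_0] = 1$.
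In the inner ball, remove $p$ small balls that $g_0$ permutes cyclically, and glue in $Q_p$ equivariantly.
The result is $Y^\circ$ with a diffeomorphism $g$.
In the mapping torus we have replaced $N_1$ by $N_p$, so $[g] = 1$.

Finally, $g^p$ twists a collar of the boundary $p+1$ times.
This number is even, and $\pi_1 SO(3) = \Z/2$.
\end{proof}

\begin{proposition}
\label{prop:R}
The algebra $R$ is semisimple.
\end{proposition}
\begin{proof}
With $g$ as above and $\zeta = e^{2\pi i/p}$, set $x_k = \frac{1}{p} \sum_{j \in \Z/p} \zeta^{-jk} [g^j]$.
Then $\sum_k x_k = [Y] = h^{p-1}$ and $\sum_k \zeta^k x_k = [g] = 1$, so:
\begin{equation}
\label{eq:congruence}
h^{p-1} - 1 = \sum_k (1 - \zeta^k) x_k
\end{equation}

Let $Y_m$ be the connected sum of $S^1 \times S^2$ with $m$ copies of $Y$.
The copies $g_1, \dots, g_m$ of $g$ act on $Z(Y_m)$ by commuting operators of order dividing $p$.
By \eqref{eq:trace}, the trace of $[g^{j_1}] \cdots [g^{j_m}]$ on $R$ is the value of $Z$ on the mapping torus of $g_1^{j_1} \cdots g_m^{j_m}$.
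This is the trace of that operator on $Z(Y_m)$.
So $\tr(x_k^m)$ is the trace of a product of commuting projections, which is an integer.
By Lemma \ref{lem:integral}, every character of $R$ sends $x_k$ to an algebraic integer.

If a character killed $h$, then \eqref{eq:congruence} would make $1-\zeta$ a unit among the algebraic integers.
But $1 - \zeta$ has norm $p$.
So $h$ is invertible.
\end{proof}

\section{Handle calculus with insertions}
\label{sec:calculus}

By Theorem \ref{thm:invertible}, every TQFT of dimension $n \geq 4$ is a finite direct sum of simple ones.
We now fix a simple $Z$, so that the $s_j$ are nonzero numbers.

\subsection{Thickenings}

A \textbf{complex} is a finite CW-complex with a map to $BSO$, that is, with a stable oriented vector bundle.
All maps are maps over $BSO$, so they are covered by stable bundle isomorphisms,
and $[K,L]$ denotes their homotopy classes.
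We take maps to be cellular when convenient.
Cells and their boundary spheres carry the trivial bundle.
A complex is \textbf{thin} if its dimension is at most $d = \lfloor n/2 \rfloor - 1$.

\begin{lemma}[{Well-known, e.g. \cite{Wall}}]
\label{lem:thickening}
Every thin complex $K$ is equivalent to an $n$-dimensional handlebody $V(K)$ with one $j$-handle for each $j$-cell.
For every $n$-manifold $W$,
the isotopy classes of orientation-preserving embeddings of $V(K)$ into the interior of $W$ correspond bijectively to $[K,W]$.
\end{lemma}

The proof is recalled in Appendix \ref{sec:appendix}.
Note that $K$ need not be connected.

\begin{definition}
For thin $K$, let $O(K) = Z(\partial V(K))$.
Given maps $f_i \colon K_i \to W$ and vectors $a_i \in O(K_i)$,
embed the $V(K_i)$ disjointly into $W$, remove their interiors, and evaluate the remaining bordism on $\bigotimes_i a_i$.
The result is the \textbf{insertion}
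\[
Z(W; a_1(f_1) \cdots a_r(f_r)) \in Z(\partial W).
\]
For $a, b \in O(K)$ and a map $f \colon K \to L$ of thin complexes, define
$ab = Z(V(K); a(\mathrm{id})\, b(\mathrm{id}))$ and $f_* a = Z(V(L); a(f))$.
\end{definition}

Embeddings can be nested, so Lemma \ref{lem:thickening} has the following immediate consequences.
The space $O(K)$ is a commutative algebra with unit $Z(V(K))$.
The $f_*$ are algebra homomorphisms and depend functorially on the homotopy class of $f$.
In particular, $O(K)$ is independent of the choice of $V(K)$, and $O(K \sqcup L) = O(K) \otimes O(L)$.
Inside any insertion, $a(f)b(f)$ may be replaced by $(ab)(f)$, and $a(g \circ f)$ by $(f_*a)(g)$, and $1(f)$ may be dropped.

\subsection{Cells and surgeries}

Let $0 \leq j \leq d+1$.
A map $\alpha \colon S^{j-1} \to W$ determines an embedding of $S^{j-1} \times D^{n-j+1}$ up to isotopy.
Let $W_\alpha$ be the result of surgery along it.
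(For $j = 0$, this is $W \sqcup S^n$.)
The trace of the surgery is equivalent to $W \cup_\alpha e^j$, and also to $W_\alpha \cup e^{n+1-j}$.
Since $n+1-j \geq d+2$, we have for thin $K$:
\begin{equation}
\label{eq:trace of surgery}
[K, W_\alpha] = [K, W \cup_\alpha e^j]
\end{equation}

\begin{definition}
For $1 \leq j \leq d+1$, let $\Delta = s_j^{-1} Z(D^j \times S^{n-j}) \in O(S^{j-1})$.
For a map $\alpha$ from $S^{j-1}$ to a thin complex, we also write $\Delta(\alpha)$ for $\alpha_* \Delta$.
\end{definition}

Inserting $s_j \Delta$ along $\alpha$ performs the surgery.
If $\alpha$ extends over $D^j$, the surgery is a connected sum with $S^j \times S^{n-j}$, and inserting $\Delta(\alpha)$ has no effect.

\begin{lemma}
\label{lem:homotopy}
Let $f, g \colon A \to K$ be maps of thin complexes.
Suppose that they become homotopic after attaching cells of dimension at most $d+1$ to $K$ along $\alpha_1, \dots, \alpha_r$.
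Then $(f_* a - g_* a) \prod_i \Delta(\alpha_i) = 0$ for all $a \in O(A)$.
\end{lemma}
\begin{proof}
By \eqref{eq:trace of surgery}, the two insertions are isotopic in the surgered $V(K)$.
\end{proof}

In particular, let $*$ be the character of $O(S^{j-1})$ induced by the map to a point.
Then $a \Delta = *(a) \Delta$ and $*(\Delta) = 1$.
So $\Delta$ is an idempotent, and $*$ is the only character that does not kill it.

\begin{definition}
Let $K' = K \cup_\alpha e^j$ be thin.
By \eqref{eq:trace of surgery}, it has a canonical map $i$ to $V(K)_\alpha$.
The \textbf{integral} over the cell is
\[
\int \colon O(K') \to O(K), \qquad \int a = Z(V(K)_\alpha; a(i)).
\]
Integrating over all cells of $K$ gives $\varepsilon_K \colon O(K) \to O(\emptyset) = \C$.
\end{definition}

A map $f \colon K \to W$ extends to $f' \colon K' \to W \cup_{f\alpha} e^j$.
Performing the surgery inside the embedded $V(K)$ gives
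\begin{equation}
\label{eq:base change}
Z(W_{f\alpha}; a(f') \cdots) = Z\big(W; (\textstyle\int a)(f) \cdots\big),
\end{equation}
where the dots stand for any further insertions into $W$.
Taking thickenings for $W$, we see that the integral is $O(K)$-linear and satisfies the \textbf{base change} rule $\int f'_* a = f_* \int a$.
Integrals over two cells attached to $K$ commute, since the two surgeries do.

\begin{lemma}
\label{lem:Frobenius}
The pairing $\varepsilon_K(ab)$ on $O(K)$ is nondegenerate.
\end{lemma}
\begin{proof}
Let $V = V(K)$.
The surgeries for all cells of $K$ build $\partial(V \times I)$ from the empty manifold.
The two ends $V \times \{0\}$ and $V \times \{1\}$ are both thickenings of $K$.
Inserting $a$ and $b$ into them leaves the cylinder $\partial V \times I$, which gives the duality pairing of $Z$.
\end{proof}

\subsection{Parallel cells and semisimplicity}

Let $K' = K \cup_\alpha e^j$ be thin, with $j \geq 1$.
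Let $K_m$ be $K$ with $m$ copies of the cell attached.
For $a \in O(K')$, let $a_i \in O(K_m)$ be its image under the $i$-th inclusion.
The copies $i$ and $k$ together form a map $\sigma_{ik} \colon S^j \to K_m$.
We set $\Delta_{ik} = \Delta(\sigma_{ik})$, so that $\Delta_{ii} = 1$.
Finally, let $t = s_{j+1} \int$, and write $t_k$ for this integral over the $k$-th copy.

\begin{lemma}
\label{lem:parallel}
\begin{enumerate}
\item[(a)] The $\Delta_{ik}$ are idempotents with $\Delta_{ik} = \Delta_{ki}$ and $\Delta_{ik} \Delta_{kl} = \Delta_{ik} \Delta_{il}$.
\item[(b)] For $i \neq k$, we have $t_k(\Delta_{ik} a_k) = a_i$.
\item[(c)] There is a constant $b$ with $\dim O(K_m) \leq b^m$ for all $m \geq 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
After attaching a cell along $\sigma_{ik}$, the identity of $K_m$ becomes homotopic to the map that folds copy $k$ onto copy $i$.
Lemma \ref{lem:homotopy} gives $\Delta_{ik} a_k = \Delta_{ik} a_i$ and $\Delta_{ik} \Delta_{kl} = \Delta_{ik} \Delta_{il}$.
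Setting $l = i$ gives the symmetry, which proves (a).

For (b), it remains to show that $t_k(\Delta_{ik}) = 1$.
By base change along the characteristic map of copy $i$, it suffices to consider a $j$-cell attached to a point.
There the claim says that surgery on $S^j \times \mathrm{pt} \subset S^j \times S^{n-j}$ gives $S^n$.

For (c), we thicken $K_m$ by attaching $m$ parallel handles to $V(K)$ inside one copy of $S^{j-1} \times D^{n-j}$.
Let $T = Z(S^1 \times -)$.
Let $y = T(D^j \times S^{n-j-1})$, which is a local operator of $T(S^{j-1} \times -)$.
Then $\dim O(K_m) = T(\partial V(K_m))$ is the value of a fixed linear form on $y^m$.
This grows at most exponentially.
\end{proof}

\begin{proposition}
\label{prop:semisimple}
The algebra $O(K)$ is semisimple for every thin complex $K$.
\end{proposition}
\begin{proof}
We use induction on the number of cells.
Adding a 0-cell does not change the algebra.
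So let $K'$ be as above, with $O(K)$ semisimple.

By Lemma \ref{lem:parallel}(a), a character of $O(K_r)$ sends $(\Delta_{ik})$ to the matrix of an equivalence relation on $\{1, \dots, r\}$.
Suppose that some character gives the discrete relation.
Pull it back along the retractions $K_m \to K_r$ that send each further cell to one of the first $r$.
This gives $r^{m-r}$ different characters of $O(K_m)$, so $r \leq b$.

For $r > b$, every character therefore kills $\det(\Delta_{ik})$.
The determinant lies in a subalgebra generated by idempotents, so it is zero.
We multiply it by $a_1 \cdots a_r$ and apply $t_1 \cdots t_r$.
By Lemma \ref{lem:parallel}, a cycle of length $\ell$ in a permutation contributes the factor $t(a^\ell)$.
Thus for $r > b$:
\[
\sum_{\pi \in S_r} \sgn(\pi) \prod_{\text{cycles } c \text{ of } \pi} t(a^{\lvert c \rvert}) = 0
\]
The left hand side is the coefficient of $x^r/r!$ in
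$\exp\big(\sum_{\ell \geq 1} (-1)^{\ell-1} t(a^\ell) x^\ell / \ell\big)$.
So this power series is a polynomial.

If $a$ is nilpotent, the exponent is a polynomial as well.
Over $\C$, the exponential of a nonconstant polynomial is never a polynomial.
So every character of $O(K)$ kills $t(a)$, which gives $t(a) = 0$ and $\varepsilon_{K'}(a) = 0$.
By Lemma \ref{lem:Frobenius}, the nilradical of $O(K')$ vanishes.
\end{proof}

\section{Recovering the gauge fields}
\label{sec:fields}

\begin{theorem}
\label{thm:fields}
Let $Z$ be a simple TQFT of dimension $n \geq 4$.
There is a finite structure $X$, whose fibre has no homotopy above degree $d$, with the following properties.
For thin $K$, the algebra $O(K)$ is naturally isomorphic to the algebra of functions on $[K,X]$.
The theory $Z$ is graded by $X$.
\end{theorem}

The proof occupies this section.
We define a functor of fields, show that fields can be glued, and then represent the functor.

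\begin{definition}
For a complex $L$ of any dimension, let $\Delta_L \in O(L^{(d)})$ be the product of the $\Delta(\alpha)$ over the attaching maps of its $(d+1)$-cells.
Let $F(L)$ be the finite set of characters $u$ of $O(L^{(d)})$ with $u(\Delta_L) = 1$.
\end{definition}

By Proposition \ref{prop:semisimple}, $O(K)$ is the algebra of functions on $F(K)$ when $K$ is thin.

\begin{lemma}
$F$ is a contravariant functor on the homotopy category of complexes, and $F(K \sqcup L) = F(K) \times F(L)$.
\end{lemma}
\begin{proof}
Let $f \colon K \to L$ be cellular, and let $\alpha$ attach a $(d+1)$-cell of $K$.
Then $f\alpha$ extends over a disk in $L^{(d+1)}$.
Lemma \ref{lem:homotopy} gives $\Delta(f\alpha) \Delta_L = \Delta_L$, so $f^*$ maps $F(L)$ to $F(K)$.
Homotopic cellular maps restrict to maps $K^{(d)} \to L^{(d)}$ that are homotopic in $L^{(d+1)}$.
By the same lemma they induce the same map on $F(L)$.
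The last claim follows from $O(K \sqcup L) = O(K) \otimes O(L)$ for thin complexes.
\end{proof}

\begin{lemma}[Gluing lemma]
\label{lem:MV}
Let $f, g \colon A \to K$ be cellular maps of complexes,
and let $L$ arise by attaching the two ends of $A \times I$ to $K$ along $f$ and $g$.
Then every $u \in F(K)$ with $f^*u = g^*u$ extends to an element of $F(L)$.
\end{lemma}
\begin{proof}
Only the $(d+1)$-skeleton of $L$ matters, and $u$ already satisfies the conditions coming from the $(d+1)$-cells of $K$.
So we may assume that $A$ and $K$ are thin.
Perform the surgeries on $V(K)$ for all cells of $L$ outside $K$, and call the result $W$.
We compute $Z(W) \in O(K)$ in two ways.

Cell by cell, \eqref{eq:base change} shows that $Z(W)$ is a multiple of $\int \cdots \int \Delta_L$,
where we integrate over the cells of $L^{(d)}$ outside $K$.

On the other hand, the handles of these surgeries assemble to $V(A) \times I$, attached along its two ends.
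So $W$ arises from $V(K)$ by removing two thickenings of $A$ and gluing in the cylinder $\partial V(A) \times I$.
This inserts the copairing dual to the pairing of Lemma \ref{lem:Frobenius}:
\[
Z(W) = \sum_{v \in F(A)} \frac{f_* \one_v \cdot g_* \one_v}{\varepsilon_A(\one_v)}
\]

Since $f^*u = g^*u$, exactly one summand is nonzero at $u$.
The integrals are $O(K)$-linear, so $\one_u \Delta_L \neq 0$ in $O(L^{(d)})$.
A character that does not kill this idempotent is the desired extension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
\emph{The space.}
We use Brown's construction \cite{Brown}.
Starting from the empty complex, we build complexes $L_1 \subset L_2 \subset \cdots$ with compatible elements $u_i \in F(L_i)$, by steps of two kinds:
\begin{itemize}
\item Given a complex $A$ and $v \in F(A)$, pass to $L_i \sqcup A$ with the element $(u_i,v)$.
\item Given $f, g \colon A \to L_i$ with $f^* u_i = g^* u_i$, attach $A \times I$ and extend $u_i$ by Lemma \ref{lem:MV}.
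\end{itemize}
Up to homotopy there are countably many complexes and countably many maps between them, and $F$ has finite values.
So we can arrange that each such task arising at any stage is carried out at some later stage.

Let $X$ be the union of the $L_i$, turned into a fibration over $BSO$.
For every complex $A$, pulling back the $u_i$ defines a natural map
$[A,X] = \operatorname{colim}_i [A,L_i] \to F(A)$.
It is surjective by the steps of the first kind and injective by those of the second.

\emph{The fibre.}
If $A$ carries the trivial bundle, then $F(A)$ is the set of free homotopy classes of maps from $A$ to the fibre $\Phi$.
This set has one element if $A$ is a point or a sphere of dimension above $d$.
So $\Phi$ is connected and has no homotopy above degree $d$.
If $\pi_1 \Phi$ has $r$ different elements, it has at least $r^{m-r}$ conjugacy classes of $m$-tuples.
Lemma \ref{lem:parallel}(c), applied to wedges of circles, then shows that $\pi_1 \Phi$ is finite.
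Each $\pi_j \Phi$ has finitely many orbits under $\pi_1 \Phi$, so it is finite too.

\emph{The grading.}
Triangulate an $n$-manifold $W$.
For a character $u$ of $O(W^{(d)})$, let $Z(W,u)$ be the insertion of $\one_u$ along the $d$-skeleton.
If $u \notin F(W)$, then $\one_u \Delta(\alpha) = 0$ for the attaching map $\alpha$ of some $(d+1)$-cell.
Inserting $\Delta(\alpha)$ into $W$ has no effect, so $Z(W,u) = 0$.
Every map from a thin complex to $W$ can be moved into the $d$-skeleton, and therefore:
\begin{equation}
\label{eq:expectation}
Z(W; a_1(f_1) \cdots a_r(f_r)) = \sum_{\psi \in [W,X]} Z(W,\psi) \prod_i a_i(f_i^* \psi)
\end{equation}
On the right, the $a_i$ are regarded as functions on fields.

This formula characterises the $Z(W,\psi)$, so they do not depend on the triangulation.
The case $r = 0$ gives $Z(W) = \sum_\psi Z(W,\psi)$.
Inserting $\one_{\psi_1}$ and $\one_{\psi_2}$ into the two parts of a composite bordism gives \eqref{eq:gluing}.
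In particular, the $Z(Y \times I,\phi)$ are orthogonal projections whose sum is the identity.
We define $Z(Y,\phi)$ as their images.
\end{proof}

\section{Recovering the gauge theory}
\label{sec:theory}

\begin{theorem}
\label{thm:main}
Let $n \geq 4$ be even.
Every $n$-dimensional TQFT is isomorphic to a finite direct sum of finite gauge theories $Z_{X,\omega,\lambda}$
whose fibres have no homotopy in degrees $\geq n/2$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:invertible} we may assume that $Z$ is simple.
Let $X$ be given by Theorem \ref{thm:fields}.
Three steps remain:
\begin{itemize}
\item The integral over a cell counts extensions of fields (Lemma \ref{lem:counting}).
\item The closed values $Z(M,\psi)$ have the form (G3) for some $\omega$ and $\lambda$ (Lemmas \ref{lem:surgery} and \ref{lem:character}).
\item A TQFT graded by $X$ with these closed values is isomorphic to $Z_{X,\omega,\lambda}$ (Lemma \ref{lem:iso}).\qedhere
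\end{itemize}
\end{proof}

\subsection{The action}

Let $K' = K \cup e^j$, and let $v \in [K',X]$ restrict to $u \in [K,X]$.
The fibre of $\Gamma(K') \to \Gamma(K)$ over a representative of $u$ is equivalent to $\Omega^j \Phi$.
Let $\nu(v)$ be the number of its components that lie in $v$.
The long exact sequence of the fibration gives:
\begin{equation}
\label{eq:weights}
\mu(K',v) = \kappa_j \, \nu(v) \, \mu(K,u), \qquad \kappa_j = \prod_{i \geq 1} \lvert \pi_{i+j} \Phi \rvert^{(-1)^i}
\end{equation}

\begin{lemma}
\label{lem:counting}
If $K'$ is thin and $j \geq 1$, then the value of $\int \one_v$ at $u$ is $\nu(v)/s_{j+1}$.
\end{lemma}
\begin{proof}
Fix a representative of $u$.
It has $r = \lvert \pi_j \Phi \rvert$ extensions over the cell, up to homotopy relative to $K$.
Let $w \in [K_r,X]$ use each of them on exactly one copy of the cell.

The function $\Delta_{ik}$ is $1$ on the fields whose restriction along $\sigma_{ik}$ is trivial, and $0$ on all others.
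These are the fields for which the copies $i$ and $k$ carry the same extension.
In any extension of $w$ to $K_{r+1}$, the last copy agrees with exactly one of the others.
So $\one_w = \one_w \sum_{i=1}^r \Delta_{i,r+1}$ in $O(K_{r+1})$.

Multiply by $(\one_v)_{r+1}$ and apply $t_{r+1}$.
Base change and Lemma \ref{lem:parallel}(b) give
$\one_w \, t(\one_v) = \one_w \sum_{i=1}^r (\one_v)_i = \nu(v) \one_w$.
\end{proof}

For a field on a closed $n$-manifold, set $z(M,\psi) = Z(M,\psi)/\mu(M,\psi)$.
This is multiplicative under disjoint union.

\begin{lemma}
\label{lem:surgery}
There is a constant $c \neq 0$ with the following property.
Let $N$ be a bordism from $M$ to $M'$ with a single handle, of index $j \leq d+1$.
Let $v$ be a field on $N$, with restrictions $\psi$ and $\psi'$.
Then $z(M',\psi') = c^{(-1)^j} z(M,\psi)$.
\end{lemma}
\begin{proof}
We first show that $z(M',\psi') = c_j \, z(M,\psi)$, where $c_j$ depends only on $j$.
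For $j = 0$, we take for $c_0$ the value of $z$ on the unique field on $S^n$, which is nonzero.

Let $j \geq 1$.
The bordism $N$ is equivalent to $M'$ with a cell of dimension at least $d+2$ attached.
Since $\Phi$ has no homotopy above degree $d$, the restriction $\Gamma(N) \to \Gamma(M')$ is an equivalence.
We identify $N$ with $M \cup_\alpha e^j$.
Then \eqref{eq:weights} gives $\mu(M',\psi') = \kappa_j \nu(v) \mu(M,\psi)$.

Fields are determined by their restrictions to the $d$-skeleton.
So by \eqref{eq:trace of surgery} and \eqref{eq:expectation}, $Z(M',\psi')$ is the insertion of $\one_v$ into $M'$ along $N^{(d)}$.
\begin{description}
\item[$j \leq d$.]
Here $N^{(d)} = M^{(d)} \cup e^j$, and $\nu(v)$ can be computed on these skeleta.
By \eqref{eq:base change} and Lemma \ref{lem:counting}, $Z(M',\psi') = s_{j+1}^{-1} \nu(v) Z(M,\psi)$.
So $c_j = (s_{j+1} \kappa_j)^{-1}$.
\item[$j = d+1$.]
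Here $N^{(d)} = M^{(d)}$ and $\kappa_j = \nu(v) = 1$.
The surgery inserts $s_j \Delta(\alpha)$, and $\Delta(\alpha)$ is $1$ at $\psi$ because $\psi$ extends over the cell.
So $c_j = s_j$.
\end{description}
Finally, a cancelling pair of handles attached to $S^n$ shows that $c_j c_{j+1} = 1$ for $0 \leq j \leq d$.
We set $c = c_0$.
\end{proof}

\begin{lemma}
\label{lem:character}
Let $n$ be even and $\lambda^2 = c$.
Then $\omega(M,\psi) = \lambda^{-\chi(M)} z(M,\psi)$ is a character of $\Omega_n^X$.
\end{lemma}
\begin{proof}
A handle of index $j$ changes the Euler characteristic of the boundary by $2(-1)^j$.
By Lemma \ref{lem:surgery}, $\omega$ is unchanged by handles of index $j \leq d+1 = n/2$.
A handle of larger index becomes one of index $n+1-j \leq n/2$ when turned upside down.
So $\omega$ is a bordism invariant.
It is multiplicative and equals $1$ on the empty manifold, so it is a homomorphism to $\C^\times$.
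\end{proof}

\subsection{From closed manifolds to the TQFT}

\begin{lemma}
\label{lem:iso}
Let $Z$ be graded by $X$, and let $Z' = Z_{X,\omega,\lambda}$.
If $Z(M,\psi) = Z'(M,\psi)$ for all closed $M$ and all $\psi$, then $Z \cong Z'$.
\end{lemma}
\begin{proof}
By \eqref{eq:gluing}, $\dim Z(Y,\phi)$ is the sum of the $Z(S^1 \times Y,\psi)$ over the fields $\psi$ restricting to $\phi$.
So it equals $\dim Z'(Y,\phi)$, which is $0$ or $1$ by (G1).
Call $(Y,\phi)$ \emph{occupied} if it is $1$.

Let $(Y,\phi)$ be occupied and null-bordant, and choose a bordism $(U,\theta)$ from it to the empty manifold.
For every bordism $(W,\psi)$ from the empty manifold to $(Y,\phi)$, the gluing law and (G2) give
\[
Z(U,\theta) \, Z(W,\psi) = Z'(U,\theta) \, Z'(W,\psi) \neq 0.
\]
Hence there is a unique isomorphism of lines $\eta \colon Z(Y,\phi) \to Z'(Y,\phi)$ that sends $Z(W,\psi)$ to $Z'(W,\psi)$ for all such $(W,\psi)$.
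By uniqueness, $\eta$ is compatible with disjoint unions and with permutations of components.

We may take the objects of the bordism category to be disjoint unions of members of a fixed set of connected manifolds.
Choose any isomorphism $\eta_0 \colon Z(Y,\phi) \to Z'(Y,\phi)$ for each connected occupied pair, and extend by tensor products.
In the free abelian group on the connected occupied pairs, the null-bordant disjoint unions form a submonoid.
On it, $\eta/\eta_0$ is a homomorphism to $\C^\times$.
This extends to the subgroup generated by the submonoid, and then to the whole group, because $\C^\times$ is divisible.
After rescaling $\eta_0$ by the extension, we have $\eta_0 = \eta$ wherever $\eta$ is defined.

Summing over $\phi$ gives monoidal isomorphisms $Z(Y) \to Z'(Y)$.
They send $Z(W)$ to $Z'(W)$ for every bordism $W$ out of the empty manifold.
In particular they preserve the copairings, and hence the duality pairings.
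Every bordism is a composite of one out of the empty manifold with a pairing, so the isomorphisms are natural.
\end{proof}

\section{Calculations and consequences}
\label{sec:consequences}

\subsection{Reading off the fibre}

Let $Z$ be simple and $1 \leq j \leq d$.
The integral of $1$ over a $j$-cell attached to a point is $s_j$ by definition.
By Lemma \ref{lem:counting} it is also $\lvert \pi_j \Phi \rvert / s_{j+1}$.
So in every dimension $n \geq 4$:
\begin{equation}
\lvert \pi_j \Phi \rvert = \frac{Z(S^j \times S^{n-j}) \, Z(S^{j+1} \times S^{n-j-1})}{Z(S^n)^2}
\end{equation}

\begin{example}
In \cite{Baerenz}, the $G$-crossed model is evaluated for the two actions of $\Z/2$ on $\Z/3$-graded vector spaces.
The values found there for $S^4$, $S^1 \times S^3$ and $S^2 \times S^2$ give $\lvert \pi_1 \Phi \rvert = 6$ in both cases.
The state spaces of $S^1 \times S^2$ are found to have dimensions $6$ and $3$.
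By Theorem \ref{thm:fields} these count conjugacy classes, so the gauge groups are $\Z/6$ and the symmetric group $S_3$.
\end{example}

\subsection{Stable diffeomorphism and partition functions}

\begin{corollary}
Let $n = 2q \geq 4$.
\begin{enumerate}
\item Closed connected $n$-manifolds that become diffeomorphic after adding the same number of summands $S^q \times S^q$
have the same value in every TQFT.
\item Two $n$-dimensional TQFTs with the same values on closed manifolds are isomorphic.
\end{enumerate}
\end{corollary}
\begin{proof}
The first claim holds because $s_q$ is invertible.

For a simple theory, $M \mapsto Z(M)/Z(S^n)$ is a character of the monoid of closed connected manifolds under connected sum.
It determines $Z(S^n)$, because $Z(S^1 \times S^{n-1}) = 1$.
Distinct characters of a monoid are linearly independent.
So the closed values of a TQFT determine those of its simple summands, with multiplicities.
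By Theorem \ref{thm:main}, the summands are finite gauge theories whose fibres have no homotopy in degrees $\geq q$.
It is proved in \cite{RSP} that two such theories with the same partition function are isomorphic.
\end{proof}

The second claim answers a question of Durhuus and Jonsson \cite{DJ} in these dimensions.
It fails for $n = 2$ \cite{Sawin}.

\subsection{Exotic spheres}

Let $n \geq 5$.
Write $\Theta_n$ for the group of homotopy $n$-spheres, and $bP_{n+1}$ for the subgroup of those that bound parallelisable manifolds.
By \cite{KM}, homotopy spheres are stably parallelisable, and $bP_{n+1} = 0$ for even $n$.
For $n \equiv 1 \bmod 4$, the group $bP_{n+1}$ has order at most two and is generated by the Kervaire sphere.

\begin{theorem}
\label{thm:spheres}
Homotopy $n$-spheres $\Sigma_0$ and $\Sigma_1$ with different classes in $\Theta_n/bP_{n+1}$ are distinguished by a finite gauge theory.
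If $n \not\equiv 1 \bmod 4$, then conversely homotopy spheres with the same class are not distinguished by any TQFT.
\end{theorem}
\begin{proof}
The idea is to replace a framing by a root of the tangent bundle, of which there are only finitely many.

Let $K$ be a finite $(n+1)$-skeleton of $BSO$, with universal stable bundle $\gamma$.
The group $J(K)$ of stable fibre homotopy types of vector bundles is finite \cite{Atiyah61}.
So there is an $m \geq 1$ such that $m\gamma$ is stably fibre homotopy trivial.
The Thom spectrum $K^{-m\gamma}$ then retracts onto its bottom cell.
Hence the framed bordism group $\pi_n^s$ injects into $\pi_n(K^{-m\gamma})$.

The $2m$-fold Whitney sum $BSO \to BSO$ is multiplication by $2m$ on homotopy groups.
So its fibre is connected and has finite homotopy groups.
Let $X \to BSO$ be the Moore--Postnikov stage that retains these groups up to degree $n+1$.
This is a finite structure.
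If an $(n+1)$-manifold has an $X$-structure, its stable tangent bundle is isomorphic to $2m\xi$ for some stable bundle $\xi$.

Suppose that some field on $\Sigma_0$ is bordant to some field on $\Sigma_1$, through a manifold $N$ with $TN \cong 2m\xi$.
The restriction of $\xi$ to $\Sigma_i$ is a torsion element of $\pi_n BSO$, so by Bott periodicity it is killed by $2$.
Thus $2\xi$ is classified by a map $N \to K$ that sends $\partial N$ to the base point.
The isomorphism $TN \cong m(2\xi)$ now gives stable framings of $\Sigma_0$ and $\Sigma_1$.
By the Pontryagin--Thom construction, their classes have the same image in $\pi_n(K^{-m\gamma})$.
So they are framed bordant, and $\Sigma_0 \cs \overline{\Sigma_1}$ lies in $bP_{n+1}$, contrary to the assumption.

Consider the elements $\sum_\psi \mu(\Sigma_i,\psi) [\Sigma_i,\psi]$ of the group algebra $\C[\Omega_n^X]$, for $i = 0, 1$.
They are nonzero, because a stable framing gives a field and the weights are positive.
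We have just shown that their supports are disjoint.
So some character $\omega$ separates them, and $Z_{X,\omega,1}(\Sigma_0) \neq Z_{X,\omega,1}(\Sigma_1)$.

The converse is trivial for even $n$.
For $n \equiv 3 \bmod 4$ it is \cite[Theorem 1]{GRW},
which states that connected sum with an element of $bP_{n+1}$ does not change the value of any TQFT.
\end{proof}

\section{Odd dimensions and related work}
\label{sec:related}

\paragraph{Odd dimensions}
The parity of $n$ enters the classification only in Lemma \ref{lem:character}.
For $n = 2q+1 \geq 5$, Theorem \ref{thm:fields} and Lemma \ref{lem:surgery} determine the effect of all handles except those of index $q+1$.
These are attached along $q$-spheres, which can link.
We expect them to contribute a higher abelian Chern--Simons theory, but we do not prove this.
We also do not decide whether some TQFT detects the Kervaire sphere.

\paragraph{Other targets}
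Section \ref{sec:spheres} uses that $Z(S^1 \times Y)$ is a nonnegative integer which can only grow when $Z(Y)$ is enlarged.
We therefore make no claim about super vector spaces or about positive characteristic.

\paragraph{Topological orders}
Lan, Kong and Wen \cite{LKW} and Lan and Wen \cite{LW} argued that $(3+1)$-dimensional topological orders are finite gauge theories.
Johnson-Freyd \cite{JF} gave a mathematical treatment in terms of higher fusion categories.
Johnson-Freyd and Reutter have announced in lectures an analogous description of fully extended semisimple theories in higher dimensions.
These approaches start from a semisimple higher category of operators.
Here we start from the vector spaces and linear maps alone, and semisimplicity is a conclusion.
Further limits on what semisimple theories can distinguish are found in \cite{Novey}.

\paragraph{Sources of the arguments}
The congruence \eqref{eq:congruence} is modelled on McKay's proof of Cauchy's theorem \cite{McKay}.
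Related congruences are used for Hopf algebras in \cite{KSZ}, and for periodic 3-manifolds in \cite{Gilmer}.
The proof of Proposition \ref{prop:semisimple} adapts an idea from the theory of graph invariants,
where exponential growth of ranks forces an identity among partitions \cite{Schrijver}.
Handling a bordism from both ends, as in Lemma \ref{lem:character}, follows Kreck \cite{Kreck}.

\appendix

\section{Details on thickenings and traces}
\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:thickening}]
Let $V$ be a handlebody with handles of index at most $d$.
The map $SO(n) \to SO$ is $(n-1)$-connected,
so $[V,W]$ is the set of homotopy classes of oriented bundle maps $TV \to TW$.
Since $V$ has no closed components,
immersion theory \cite{Phillips} identifies these with regular homotopy classes of orientation-preserving immersions.
As $2d+1 < n$, a generic immersion is injective on the $d$-dimensional spine of $V$,
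and so is a generic regular homotopy at every time.
Shrinking $V$ into a small neighbourhood of the spine turns them into embeddings and isotopies.

We construct $V(K)$ cell by cell.
The inclusion $\partial V \to V$ is $(n-d-1)$-connected,
so the attaching map of a $j$-cell with $j \leq d$ can be moved into $\partial V$.
By the same argument in dimension $n-1$,
it is represented by an embedding of $S^{j-1} \times D^{n-j}$ that induces the given stable trivialisation.
We attach a handle along this embedding.
\end{proof}

\begin{lemma}[Well-known]
\label{lem:integral}
Let $x$ be a complex matrix with $\tr(x^m) \in \Z$ for all $m \geq 1$.
Then its eigenvalues are algebraic integers.
\end{lemma}
\begin{proof}
Let $y_1, \dots, y_r$ be the distinct nonzero eigenvalues.
Their multiplicities are positive integers.
Inverting a Vandermonde matrix expresses $y_i^m$ as a linear combination of $\tr(x^m), \dots, \tr(x^{m+r-1})$,
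with coefficients independent of $m$.
So $\Z[y_i]$ is contained in a finitely generated abelian group, and $y_i$ is integral.
\end{proof}

\end{document}
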